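\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EF}{\mathcal{E}}
\newcommand{\Crit}{\textup{\textsc{Crit}}}
\newcommand{\Unsound}{\textup{\textsc{Unsound}}}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPP}{\mathsf{PPP}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{The Complexity of Finding One More Critical Node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  When a network is too large to list, the critical nodes of its
  landscape must be found one at a time. We study the cost of finding
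  one more when topology guarantees that it exists. We construct a
  fixed low-energy region in a lattice, with five critical nodes and
  the homology of a point, above which every landscape has a sixth
  critical node. Finding any such node, of any index, is complete for
  the class of total search problems associated with extended Frege
  proofs. The task is therefore at least as hard as every problem in
  $\PLS$, $\PPA$ and $\PPP$. The hardness extends to Morse functions
  on $\RR^{27}$.
\end{abstract}

\maketitle

The minima and saddles of an energy function summarize the stable
states of a system and the transitions among them \cite{Wales}. E, Lu
and Yao \cite{ELY} carried this picture over to networks. They defined
critical nodes of all indices and proposed to find them by persistent
homology, in time polynomial in the number of nodes. The full
conformation network of a molecule, however, is exponentially large.
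One can evaluate the energy at any node, but one cannot visit them all.

In such a network one keeps a list of the critical nodes found so far,
and Morse theory sometimes shows that the list is incomplete. Two
minima, for instance, require a saddle between them. This leads to the
question of the present paper: \emph{if topology guarantees that a
  landscape has one more critical node, how hard is it to find one?}

Problems whose solutions are guaranteed to exist, and are easy to
check, are classified by the argument behind the guarantee
\cite{JPY,Pap}. Descent gives the class $\PLS$, Brouwer's theorem gives
$\PPAD$, parity gives $\PPA$, and the pigeonhole principle gives
$\PPP$. Earlier classifications for landscapes stay within these
classes. Finding a point where gradient descent stops on a bounded
domain is complete for $\PPAD\cap\PLS$ \cite{FGHS}, and the
unconstrained problem is $\PLS$-complete \cite{HZ}; see \cite{AH} for
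further hardness results. All four classes lie in a class $\EF$ defined
by extended Frege proofs. Complete problems for $\EF$ were given by
Ko{\l}odziejczyk, Nguyen and Thapen \cite{KNT}, by Kraj\'{\i}\v{c}ek
\cite{Kra}, and by Beckmann and Buss \cite{BB}; see also \cite{GP}. The
input of each is a purported proof, or a computation together with its
correctness conditions.

We show that finding one more critical node is complete for $\EF$. The
input is just an energy function on a lattice of fixed dimension, and
any new critical node is accepted. To our knowledge this is the first
geometric problem that is complete for $\EF$. The missing node is forced
by the fundamental group of the low-energy region, so neither persistent
homology nor the Morse inequalities predict it.

The proof turns a purported refutation into a landscape in which correct
inferences create no critical nodes. Conjunctions become commutators, as
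in Barrington's theorem \cite{Bar}. Case analysis is replaced by a lemma
on direct powers of a superperfect group, a relative of Bridson's short
presentations of such powers \cite{Bri}. The topology comes from
Whitehead's collapses \cite{Whi} and Forman's discrete Morse theory
\cite{For}. The use of group theory to force critical points appears,
in a different setting, in the work of Nabutovsky and Weinberger
\cite{NW}. Proofs are in the Supplementary Information (SI).

\section{Landscapes, Wells and Critical Nodes}

\subsection{Lattice landscapes}

Our network is a box $V=\prod_{i=1}^d\{0,\dots,N_i\}$ with
nearest-neighbor edges. The dimension $d$ is fixed and the $N_i$ are
written in binary. The energy $h:V\to\NN$ is given by a Boolean circuit.
Ties are broken lexicographically, so we treat $h$ as injective. For
$U\subseteq V$, let $[U]$ be the cubical complex of all unit cubes, of
any dimension, whose corners lie in $U$.

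\subsection{Critical nodes}

The definition in \cite{ELY} refers to entire attraction basins, which
we cannot inspect. We use the customary local test \cite{Ban,Knill}. A
\emph{lower cube} at $u$ is a cube of $[V]$ whose highest corner is $u$.
It is spanned from $u$ by a set of directions $\pm e_i$. The nonempty
sets of directions obtained in this way form a simplicial complex, the
\emph{lower link} $\Lambda(u)$. When the flooding from low to high
energy reaches $u$, a cone over $\Lambda(u)$ is attached to the flooded
region.

A node is \emph{regular} if its lower link is contractible, and
\emph{critical} otherwise. It has \emph{index $k$} if
$\Lambda(u)\simeq S^{k-1}$. Local minima have empty lower link and
index $0$. Since $d$ is fixed, these properties are read from a finite
table.

\subsection{Wells}

A \emph{well} is a fixed finite connected set $Z\subset\NN^d$. It stands
for the low-energy region that has already been explored. It defines the
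following problem.

\begin{quote}
  $\Crit(Z)$: given a landscape on a box $V\supseteq Z$, with the nodes
  of $Z$ declared lower than all others, find a critical node outside
  $Z$.
\end{quote}

All reductions below are polynomial-time many-one reductions. Let $\EF$
be the class of search problems reducible to an NP search problem that
is provably total in Buss's theory $V^1_2$ \cite{Buss}. This theory has
induction for $\Sigma^{1,b}_1$ formulas, which may assert the existence
of an exponentially large table satisfying local conditions.
Equivalently, $\EF$ consists of the problems reducible to finding an
error in an exponentially long extended Frege proof of a contradiction,
described by a circuit. It contains $\PLS$, $\PPA$ and $\PPP$, and hence
$\PPAD$; see \cite{BB}.

\begin{prop}[Existence]\label{prop:exist}
  Suppose that $\pi_1[Z]$ has a nontrivial finite quotient. Then every
  instance of $\Crit(Z)$ has a node $u\notin Z$ such that some
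  component of $\Lambda(u)$ is not simply connected. This is provable
  in $V^1_2$, so $\Crit(Z)\in\EF$.
\end{prop}

Our main result is a matching lower bound.

\begin{thm}[Completeness]\label{thm:main}
  There is a well $Z_*\subset\NN^{27}$ for which $\Crit(Z_*)$ is
  $\EF$-complete. The complex $[Z_*]$ has the integral homology of a
  point, and $Z_*$ can be ordered so that it has exactly five critical
  nodes, of indices $0,1,1,2,2$.
\end{thm}

In the hard instances every lower link is a cone or the boundary of a
simplex. The theorem therefore holds for every notion of critical node
between ``the lower link is not a cone'' and the condition in
Proposition~\ref{prop:exist}.

\subsection{Smooth landscapes}

Let $P=2[Z_*]\subset\RR^{27}$, and let $P'$ be its open
$3/4$-neighborhood in the maximum norm. The inclusion $P\subset P'$ is
not null-homotopic (see the SI). Suppose that a $C^2$ function $f$ tends
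to $+\infty$ at infinity and satisfies
\begin{equation}\label{eq:well}
  \max_P f<\lambda<\inf_{\RR^{27}\setminus P'} f .
\end{equation}
Then $f$ has a critical point with value at least $\lambda$. Otherwise
$\{f\le\lambda\}$ would be a contractible set lying between $P$ and
$P'$.

\begin{thm}[Smooth hardness]\label{thm:smooth}
  There is a constant $\varepsilon_0>0$ with the following property.
  From an instance of any problem in $\EF$ one can construct, in
  polynomial time, a number $\lambda$ and a $C^2$ Morse function
  $f:\RR^{27}\to\RR$ such that:
  \begin{enumerate}
  \item $f$ is piecewise polynomial, and $f$ and its first two
    derivatives can be evaluated at rational points in polynomial time;
  \item $f$ tends to $+\infty$, satisfies \eqref{eq:well}, and has
    exactly five critical points below $\lambda$;
  \item any rational point $x$ with $f(x)\ge\lambda$ and
    $|\nabla f(x)|<\varepsilon_0$ yields a solution of the instance in
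    polynomial time.
  \end{enumerate}
\end{thm}

Distances and derivatives in this construction are exponentially large,
so the theorem concerns computation to high relative precision.

\section{Hiding Critical Nodes using the Fundamental Group}

\subsection{Purported refutations}

A \emph{purported refutation} consists of gates and lines. Each gate
$y_i$ is defined as a Boolean function of at most two earlier gates;
constants are allowed. Each line is a clause with at most three literals
in the $y_i$, and it cites at most four items, each an earlier line or
the definition of a gate. The last line is the empty clause. There may
be exponentially many gates and lines. They are returned by circuits,
whose ill-formed outputs are read as fixed defaults.

A line is \emph{sound} if it is a logical consequence of the items it
cites. The gate definitions are satisfiable, so some line is unsound.
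Let $\Unsound$ be the problem of finding one. The following is a
bounded-width form of Kraj\'{\i}\v{c}ek's theorem \cite{Kra}.

\begin{lem}\label{lem:unsound}
  Every problem in $\EF$ reduces to $\Unsound$.
\end{lem}

\subsection{From clauses to relators}

We use the binary icosahedral group, of order $120$,
\begin{equation}\label{eq:ico}
  \Pi=\langle\, a,b \mid (ab)^2a^{-3},\ a^3b^{-5}\,\rangle .
\end{equation}
The exponent sums of the relators form a matrix of determinant $-1$.
Hence the presentation complex is acyclic and $H_1(\Pi)=H_2(\Pi)=0$.

For a finite set $S$ of gates, let $\Pi_S$ be the group of all functions
$\{0,1\}^S\to\Pi$. For $S'\subseteq S$ we regard $\Pi_{S'}$ as the
subgroup of functions that depend only on $S'$. For $g\in\Pi$ and
$A\subseteq\{0,1\}^S$, let $g_A$ be the function equal to $g$ on $A$ and
to $1$ elsewhere. Then
\begin{equation}\label{eq:comm}
  [g_A,g'_B]=[g,g']_{A\cap B}.
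\end{equation}
Since $\Pi$ is perfect, it follows that $\Pi_S$ is generated by the
constants $a,b$ and the functions
\[
  x_{i,p}:\alpha\mapsto p(\alpha_i),
  \qquad i\in S,\quad p:\{0,1\}\to\Pi .
\]
The key fact is that its relations need only three gates at a time.

\begin{lem}[Three gates suffice]\label{lem:three}
  Let $\Gamma$ be a group. Suppose that homomorphisms
  $\phi_{S'}:\Pi_{S'}\to\Gamma$ are given for all $S'\subseteq S$ with
  $|S'|\le3$, and that they agree under inclusions. Then they extend to
  a homomorphism $\Pi_S\to\Gamma$.
\end{lem}

We now treat $a,b,x_{i,p}$ as letters and fix the following nonempty
words. They are chosen consistently under order-preserving renaming of
gates.
\begin{itemize}
\item For $|S|\le3$, the list $R(S)$ is a finite set of defining
  relators for $\Pi_S$. For $S=\emptyset$ we take those in
  \eqref{eq:ico}.
\item If $y_i=\mathrm{op}(y_j,y_k)$, the \emph{definition} of $x_{i,p}$
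  sets it equal to a word for the element
  $\alpha\mapsto p(\mathrm{op}(\alpha_j,\alpha_k))$ of $\Pi_{\{j,k\}}$.
  Gates with fewer inputs are treated in the same way.
\item For a line $C$, let $A$ be the set of assignments to its gates
  that falsify it. The list $R(C)$ consists of words for $a_A$ and
  $b_A$. For the empty clause these words are $a$ and $b$.
\end{itemize}

\begin{prop}[Local derivations]\label{prop:derive}\
  \begin{enumerate}
  \item Let $1\le|S|\le3$ and $i=\max S$. Let $U$ consist of
    $S\setminus\{i\}$ and the inputs of $y_i$. Then $R(S)$ follows from
    the definitions of the $x_{i,p}$ and the lists $R(S')$ with
    $S'\subseteq U$.
  \item Let $C$ be a sound line, and let $U$ be the set of at most $15$
    gates occurring in $C$ or in the items it cites. Then $R(C)$ follows
    from the relators and definitions of those items and the lists
    $R(S')$ with $S'\subseteq U$.
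  \end{enumerate}
\end{prop}

Thus a refutation with no unsound line would derive $a=b=1$ from
\eqref{eq:ico} in steps of bounded size.

\subsection{From relators to a cone}

A \emph{schedule} of a finite simplicial complex $Y$ from a subcomplex
$A$ is an ordered partition of $Y\setminus A$ into steps, such that $A$
together with any initial run of steps is a subcomplex. Each step is
either a \emph{single} simplex or a \emph{pair} $\sigma\subset\tau$ with
$\dim\tau=\dim\sigma+1$. A schedule without singles is a collapse
$Y\searrow A$ run backwards.

A complex and its schedule are \emph{explicit} if the vertices have
names of polynomial length and the following tasks take polynomial time:
deciding whether a set of names is a simplex, finding its step, and
computing an integer time stamp that orders the steps. We write $v*Y$
for a cone and $\sd Y$ for the barycentric subdivision.

\begin{prop}[Realization by a cone]\label{prop:cone}
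  There is a fixed complex $K_0$, homotopy equivalent to the
  presentation complex of \eqref{eq:ico}, which has a schedule from
  $\emptyset$ with five singles, of dimensions $0,1,1,2,2$. From an
  instance of $\Unsound$ one obtains in polynomial time:
  \begin{enumerate}
  \item an explicit cone $T=v'*L$, where $L\supset K_0$ is the
    barycentric subdivision of a $12$-dimensional complex;
  \item an explicit schedule of $T$ from $K_0$, each of whose singles
    yields an unsound line in polynomial time.
  \end{enumerate}
\end{prop}

\subsection{From a cone to a lattice}\label{sec:lattice}

Give $v'$ the color $0$. Give a vertex of $L$ the color $k+1$ if it is
the barycenter of a $k$-simplex. The vertices of any simplex of $T$ then
have different colors. Name the vertices of $L$ by distinct even
integers in $[0,N]$, with fixed names in a fixed interval $[0,c]$ for
those of $K_0$. We take $N\ge c$ and
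\[
  V=\{0,1\}^{14}\times\{0,\dots,N\}^{13}.
\]
Write a node as $(J,z)$, where $J\subseteq\{0,\dots,13\}$ and
$z=(z_1,\dots,z_{13})$. It \emph{represents} a nonempty simplex $\sigma$
of $T$ if $J$ is the set of colors of $\sigma$ and, for each
$j\in J\setminus\{0\}$, the vertex of color $j$ has name $z_j$. The
coordinates $z_l$ with $l\notin J$ are \emph{free}. The well $Z_*$ is
the set of nodes with $z\in[0,c]^{13}$ that represent simplices of
$K_0$.

Concatenate the two schedules of Proposition~\ref{prop:cone}. Among the
nodes representing $\sigma$, the \emph{base node} is the one whose free
coordinates are zero, with one exception. If $\sigma\subset\tau$ is a
pair whose extra vertex has color $j\ne0$, then $z_j$ is set to the name
of that vertex.

The \emph{scheduled order} on representing nodes goes step by step.
Within a pair $\sigma\subset\tau$, the nodes of the \emph{larger}
simplex $\tau$ come first. Nodes of the same simplex are sorted by
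$\ell^1$ distance from its base node. The energy $h$ lists $V$ in five
phases, with remaining ties broken lexicographically:
\begin{enumerate}
\item the nodes of $Z_*$, in scheduled order;
\item the other nodes representing simplices of $K_0$, by increasing
  $\|z\|_1$;
\item the remaining representing nodes, in scheduled order;
\item the nodes with $J=\emptyset$;
\item all other nodes, by increasing $|J|$.
\end{enumerate}
This order is given by an integer key computable in polynomial time.

\begin{prop}[Realization by a landscape]\label{prop:lattice}
  If $u$ is the base node of a single of dimension $k$, then
  $\Lambda(u)$ is the boundary of a $k$-simplex. Every other lower link
  is a cone. Moreover $[Z_*]\simeq K_0$.
\end{prop}

Theorem~\ref{thm:main} follows. The well $Z_*$ is independent of the
instance, and it has the stated homology and critical nodes. Since
$\pi_1[Z_*]=\Pi$, Proposition~\ref{prop:exist} gives membership in
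$\EF$. A critical node outside $Z_*$ represents a single outside $K_0$,
which yields an unsound line. Lemma~\ref{lem:unsound} then gives
hardness.

\section{Examples}

\subsection{The icosahedral well}

Flood $Z_*$ and record the barcode over any field. When the well is
full, every bar has ended except the bar of the global minimum. This is
what one would see after flooding the whole box. The five critical nodes
satisfy the Poincar\'e--Hopf identity $1-2+2=1$ and all Morse
inequalities for the box. These tests give no sign that the list is
incomplete, yet a sixth critical node always exists. The group
responsible also occurs in molecular models: $\Pi$ is the fundamental
group of $SO(3)/A_5$, the space of orientations of a rigid icosahedral
molecule.

\subsection{Minimization and path following}

One might try to find the missing node by minimizing an auxiliary merit
function, possibly on a much larger state space. If any local minimum of
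an efficiently computable merit function would do, then $\Crit(Z_*)$
lies in $\PLS$. By Theorem~\ref{thm:main}, this forces
$\PPA\cup\PPP\subseteq\PLS$. Likewise, a reduction to Brouwer fixed
points would force $\PLS\subseteq\PPAD=\PPA=\PPP$.

\subsection{Equilibria, collisions and factoring}

A polynomial-time algorithm for $\Crit(Z_*)$ would compute approximate
Nash equilibria, and it would find a collision in every compressing hash
function \cite{Pap}. It would also factor integers in randomized
polynomial time, because factoring has a randomized reduction to $\PPA$
\cite{Jer}.

\section{Discussion and Conclusion}

The cost of finding a critical node depends on why the node must exist.
A local minimum is guaranteed by descent. A node guaranteed by a finite
quotient of the fundamental group can be as hard to find as anything
whose existence is provable in $V^1_2$, and it is never harder. This is
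already the case for one fixed well.

These are worst-case statements about networks given by circuits. They
do not affect networks small enough to be listed, such as the examples
in \cite{ELY}. Like other completeness theorems, they give no
unconditional lower bound on running time. We have not tried to reduce
the dimension $27$, most of which comes from a general theorem on
collapsing products. The least dimension in which
Theorem~\ref{thm:main} holds remains to be determined.

\bigskip

\renewcommand{\thesection}{S-\arabic{section}}
\setcounter{section}{0}

\section*{Supplementary Information}

\section{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
  Let $H$ be a nontrivial finite quotient of $\pi_1[Z]$. Consider
  labelings $\ell$ of oriented edges by elements of $H$, with
  $\ell(w,u)=\ell(u,w)^{-1}$. Call $\ell$ \emph{flat} on $U$ if the
  product around every square of $[U]$ is $1$. The quotient map gives a
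  flat labeling on $Z$ and a closed walk in $Z$ whose product is not
  $1$.

  Suppose that for every $u\notin Z$ all components of $\Lambda(u)$ are
  simply connected. We extend $\ell$ in order of energy. Assume that it
  is flat on the nodes below $u$. For an edge $\{\delta,\delta'\}$ of
  $\Lambda(u)$, put
  \[
    m(\delta,\delta')=\ell(u+\delta,u+\delta+\delta')\,
    \ell(u+\delta+\delta',u+\delta').
  \]
  A triangle of $\Lambda(u)$ corresponds to a lower $3$-cube. The
  product of $m$ around the triangle is the product of $\ell$ around the
  hexagon bounding the three squares of that cube which avoid $u$. It is
  therefore $1$. As the components of $\Lambda(u)$ are simply connected,
  we can choose labels with
  $\ell(u,u+\delta)\,m(\delta,\delta')=\ell(u,u+\delta')$ for all its
  edges. Every lower square at $u$ then has product $1$.

  In the end $\ell$ is flat on $V$. But the closed walk can be
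  contracted across squares of the bounding box of $Z$, so its product
  is $1$. This is a contradiction.

  The argument is an induction on $e$ for the statement that some table
  extends the given labeling flatly to $Z$ and all nodes of energy below
  $e$. This statement is $\Sigma^{1,b}_1$. The induction step adds at
  most $2d$ labels by a fixed finite case analysis, and the final
  contradiction involves a fixed finite set of squares. Hence the proof
  can be carried out in $V^1_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unsound}]
  By \cite[Theorem 3.1]{Kra}, the following problem is $\EF$-complete. A
  circuit describes a sequence of gates with no input variables, and
  clauses $B_1,\dots,B_n$ of unrestricted width. It tells which literals
  lie in each clause and how the clause is justified. Each clause is
  supposed to be a defining clause of a gate, to contain the constant
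  $1$, or to follow from earlier clauses by weakening or resolution. The
  clause $B_n$ is supposed to be empty. One must find an ill-formed
  instruction, or a clause and a literal at which a requirement fails.

  List all literals as $t_1,\dots,t_m$, using a constant gate for $1$.
  Add gates $e_{k,0}=0$ and
  \[
    e_{k,i}=
    \begin{cases}
      e_{k,i-1}\vee t_i,& t_i\in B_k,\\
      e_{k,i-1},&\text{otherwise}.
    \end{cases}
  \]
  For each $k$ we write a block of lines that derives the unit clause
  $e_{k,m}$.

  Suppose that $B_k$ is declared to be the resolvent of $B_j\ni t$ and
  $B_{j'}\ni\neg t$. Write the lines $\neg e_{j,i}\vee e_{k,i}\vee t$
  for $i=0,\dots,m$. Each cites its predecessor, if any, and the
  definitions of $e_{j,i}$ and $e_{k,i}$. Line $i$ is sound unless
  $t_i\ne t$ and $t_i\in B_j\setminus B_k$, which violates the
  resolution rule. From $e_{j,m}$ infer $e_{k,m}\vee t$. Obtain
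  $e_{k,m}\vee\neg t$ in the same way, and infer $e_{k,m}$. For
  weakening, use one such chain without $t$.

  Suppose that $B_k$ is declared to be an initial clause. For each of
  the at most three literals $t_j$ that it should contain, write the
  chain $\neg t_j\vee e_{k,i}$, $j\le i\le m$. It is sound unless
  $t_j\notin B_k$. The last lines of these chains and the relevant gate
  definition imply $e_{k,m}$.

  If the instruction for $B_k$, or for the gate it defines, is
  ill-formed, write $e_{k,m}$ with no citation. Finally write the chain
  $\neg e_{n,i}$, $0\le i\le m$, whose line $i$ is sound unless
  $t_i\in B_n$, and infer the empty clause.

  Pad the blocks with tautologies to a common length, so that line
  numbers are easy to compute. Every unsound line identifies an error in
  the original instance.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
  We may assume that $S\ne\emptyset$ and that the given images generate
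  $\Gamma$. Then $\Gamma$ is perfect. For $i\in S$ and $s\in\{0,1\}$,
  let $L_i^s$ be generated by the images of all $g_A$ with
  \[
    A=\{\alpha:\alpha_i=s,\ \alpha_j=s'\},\qquad j\in S,\ s'\in\{0,1\}.
  \]
  A generator of $L_i^0$ and a generator of $L_i^1$ come from functions
  with disjoint supports in a single group $\Pi_{\{i,j,k\}}$. Hence
  $L_i^0$ and $L_i^1$ commute. They generate $\Gamma$, because every
  half-cube $\{\alpha_j=s'\}$ splits according to $\alpha_i$.

  Let a bar denote passage to the quotient by the center of $\Gamma$.
  By Gr\"un's lemma, a perfect group modulo its center has trivial
  center. Therefore $\bar\Gamma=\bar L_i^0\times\bar L_i^1$ for each
  $i$. Any direct factor $M$ of $\bar\Gamma$ is perfect and normal, so
  \[
    M=[M,\bar\Gamma]=[M,\bar L_i^0]\,[M,\bar L_i^1]
     =(M\cap\bar L_i^0)\times(M\cap\bar L_i^1).
  \]
  Applying this for each $i$ in turn gives
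  $\bar\Gamma=\prod_\alpha\bar\Gamma_\alpha$, where
  $\bar\Gamma_\alpha=\bigcap_i\bar L_i^{\alpha_i}$. Let $\pi_\alpha$ be
  the projections, and define a homomorphism $\Pi_S\to\bar\Gamma$ by
  \[
    \bar\phi(f)=\prod_\alpha
    \pi_\alpha\bigl(\bar\phi_\emptyset(f(\alpha))\bigr).
  \]
  For $A=\{\alpha_i=s\}$, the element $\bar\phi(g_A)$ is the component
  of $\bar\phi_\emptyset(g)$ in $\bar L_i^s$. Since $g=g_Ag_{A^c}$, this
  component is $\bar\phi_{\{i\}}(g_A)$. Thus $\bar\phi$ extends all the
  maps $\bar\phi_{S'}$.

  The K\"unneth formula gives $H_1(\Pi_S)=H_2(\Pi_S)=0$, so every
  central extension of $\Pi_S$ splits. Hence $\bar\phi$ lifts to a
  homomorphism $\phi:\Pi_S\to\Gamma$. Two homomorphisms from a perfect
  group that agree modulo the center are equal. So $\phi$ extends each
  $\phi_{S'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:derive}]
  Let $\Gamma$ be any group in which the assumed relators and
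  definitions hold. In both parts, Lemma~\ref{lem:three} gives a
  homomorphism $\phi:\Pi_U\to\Gamma$ that sends each generator to the
  element of the same name.

  (1) Computing $y_i$ from its inputs defines a map
  $\{0,1\}^U\to\{0,1\}^S$, and hence a homomorphism $\Pi_S\to\Pi_U$. By
  the definitions of the $x_{i,p}$, its composite with $\phi$ again
  sends each generator to the element of the same name. So $R(S)$ holds
  in $\Gamma$.

  (2) Call $\alpha\in\{0,1\}^U$ \emph{dead} if $\phi(g_{\{\alpha\}})=1$
  for all $g\in\Pi$. Suppose that elements of $\ker\phi$ take every
  value in $\Pi$ at $\alpha$. Their commutators with the
  $g_{\{\alpha\}}$ lie in $\ker\phi$, and $\Pi$ is perfect, so $\alpha$
  is dead.

  This applies if $\alpha$ falsifies a cited line, since $g_A\in\ker\phi$
  for all $g$, where $A$ is the falsifying set of that line. It also
  applies if $\alpha$ violates a cited definition
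  $y_i=\mathrm{op}(y_j,y_k)$. Indeed, take $p(0)=1$ and $p(1)=g$. The
  function
  $\alpha'\mapsto p(\alpha'_i)\,p(\mathrm{op}(\alpha'_j,\alpha'_k))^{-1}$
  lies in $\ker\phi$ and has value $g^{\pm1}$ at $\alpha$.

  By soundness, every assignment that falsifies $C$ is of one of these
  two kinds. All such assignments are dead, so $R(C)$ holds in $\Gamma$.
\end{proof}

For Proposition~\ref{prop:cone} we use three known facts about finite
complexes.
\begin{enumerate}
\item[(F1)] Stellar subdivisions, and hence barycentric subdivisions,
  preserve the relation $Y\searrow A$ \cite{Whi}.
\item[(F2)] A null-homotopic simplicial map $A\to Y$ extends to a
  simplicial map $D\to Y$, where $D\supset A$ is collapsible and
  $\dim D=\dim A+1$. Indeed, relative simplicial approximation
  \cite{Zee} gives an extension to an iterated barycentric subdivision,
  modulo $A$, of the cone over $A$. This complex is collapsible by (F1).
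\item[(F3)] If $F$ is contractible of dimension $4$ and $\widehat F$ is
  a piecewise linear triangulation of $F\times[0,1]^8$, then
  $\sd^r\widehat F$ is collapsible for some $r\ge1$. Indeed, Cohen
  \cite{Coh} proved that $F\times[0,1]^{2n}$ is a collapsible polyhedron
  whenever $F$ is contractible of dimension $n\ge3$. Adiprasito and
  Benedetti \cite{AB} proved that a complex which is PL homeomorphic to
  a collapsible one becomes collapsible after finitely many barycentric
  subdivisions.
\end{enumerate}

We also use three constructions. In bounded dimension the first two
preserve explicitness. The third is applied only to domains of bounded
size.

\emph{Coning.} Suppose that $E\subseteq Y$ has a schedule from a vertex
$e$, and let $v$ be a new vertex. Then $Y\cup v*E$ has a schedule from
$Y$. It begins with the pair $\{v\}\subset\{v,e\}$ and continues with
the steps of $E$ joined to $v$. Its singles correspond to those of $E$.

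\emph{Subdividing.} A schedule of $Y$ from $A$ gives one of $\sd Y$ from
$\sd A$. Replace each pair by pairs, using (F1) and one fixed collapse
in each dimension. Replace each single by the simplices that subdivide
its interior, taken as singles in order of dimension.

\emph{Cylinders.} Let $\phi:D\to Y$ be simplicial, with $D$ disjoint
from $Y$ and with ordered vertices. Let $\Cyl(\phi)$ consist of $Y$ and
all faces of the sets
\[
  \{\phi(v_0),\dots,\phi(v_i),v_i,\dots,v_k\},
  \qquad \{v_0<\dots<v_k\}\in D .
\]
It is the union of $Y$ and a simplicial image of the staircase
triangulation of $D\times[0,1]$, so the inclusion of $D$ is homotopic to
$\phi$. Each new simplex has the form $\rho\cup\sigma$, where
$\emptyset\ne\sigma\in D$ and $\rho$ is a possibly empty simplex of $Y$.
For fixed $\sigma$, the family of such $\rho$ is closed under taking
subsets and under adding $q=\phi(\min\sigma)$. For $q\notin\rho$, pair
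$\rho\cup\sigma$ with $\rho\cup\{q\}\cup\sigma$, and order the pairs by
$(|\sigma|,|\rho|)$. This shows that $\Cyl(\phi)\searrow Y$. If $\phi$
is an isomorphism, then $\Cyl(\phi)$ triangulates $D\times[0,1]$ and, by
symmetry, collapses to either end.

Let $\Cone(\phi)$ be $\Cyl(\phi)$ with a cone over $D$ attached. If $D$
is collapsible, coning shows that $\Cone(\phi)\searrow Y$.

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
  \emph{Step 1: the derivation.} Each letter will be a $4$-cycle through
  a base vertex $o$, and these cycles will meet only at $o$. A word $w$
  then gives a simplicial map $\gamma_w$ from a cycle of length $4|w|$,
  with a standard vertex order. Call $\Cone(\gamma_w)$ the \emph{cell}
  of $w$. Its shape depends only on $w$. Let $K$ consist of the cycles
  $a,b$ and the cells of the two relators in \eqref{eq:ico}. It is a
  $2$-complex homotopy equivalent to the presentation complex.

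  We build $X\supset K$ in stages. For $i=1,2,\dots$, we add the letters
  $x_{i,p}$ and then cells for all lists $R(S)$ with $\max S=i$. After
  the last gate, we add cells for the lists $R(C)$, line by line. Every
  stage uses new vertices. There are three kinds of stage.
  \begin{enumerate}
  \item[(a)] A letter $x$ is defined by a word $w$. Map a \emph{path} of
    length $4|w|$ along $w$, and attach the complex $\Cone(\cdot)$ of
    this map. Let $x$ be the $4$-cycle through $o$, the first vertex of
    the path, the apex, and the last vertex of the path. Then $x=w$ in
    the fundamental group. A path is collapsible, so the stage has no
    singles.
  \item[(b)] A relator $w$ belongs to some $R(S)$, or to $R(C)$ for a
    sound line $C$. Let $Y$ be the union of the cycles, cells and pieces
    of type (a) that correspond to the letters and premises in
    Proposition~\ref{prop:derive}. They are already present, and
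    $\gamma_w$ is null-homotopic in $Y$. Extend $\gamma_w$ to
    $\phi:D\to Y$ by (F2), extend the vertex order to $D$, and attach
    $\Cone(\phi)$. This complex contains the cell of $w$, and the stage
    has no singles.
  \item[(c)] A relator belongs to $R(C)$ for an unsound line $C$. Attach
    its cell, taking the new simplices as singles in order of dimension.
  \end{enumerate}

  The complex $Y$ in (b) uses the cells of earlier relators but not
  their fillings. Hence only finitely many pairs $(Y,w)$ occur, up to
  renaming, over all instances. We fix one $\phi$ for each of them. All
  stages then have bounded size.

  Name a vertex by its stage and its number within that stage. A simplex
  belongs to the latest stage among its vertices, and that stage can be
  computed from a bounded number of gates and lines. So $X$ and its
  schedule from $K$ are explicit. We have $\dim X\le3$, and every single
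  identifies an unsound line.

  \medskip
  \emph{Step 2: a fixed contractible core.} Let $K'\subseteq X$ be the
  union of $K$ and the cells of $a$ and $b$ supplied by the last line.
  This complex is simply connected, and its shape does not depend on the
  instance. Since $K$ is acyclic, the obstruction groups
  $H^i(K;\pi_i(K'))$ vanish for $i\ge1$. Hence the inclusion $K\to K'$
  is null-homotopic.

  Let $K_1$ be a disjoint copy of $K$. By (F2), the map $K_1\to K'$
  extends to a fixed simplicial map $\phi:D\to K'$, with $D$ collapsible
  of dimension $3$. Put $M=\Cyl(\phi)$, so that $M\cap X=K'$. Let
  $D^+\subseteq M$ be the union of $D$ and the cylinder between $K_1$
  and $K$. Then $D^+\searrow D$, so $D^+$ is collapsible, and
  $D^+\cap X=K$. With a new vertex $v$, define
  \[
    T_1=X\cup M\cup v*(X\cup D^+),\qquad F=M\cup v*(K'\cup D^+).
  \]

  The complex $F$ is fixed and has dimension $4$. We claim that it is
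  contractible. We have $H_*(K'\cup D^+,K')=H_*(D^+,K)=0$ and
  $H_*(M,K')=0$. Hence $H_*(M,K'\cup D^+)=0$, and $F$ is acyclic. Since
  $M\simeq K'$ is simply connected and $K'\cup D^+$ is connected, $F$ is
  simply connected by van Kampen's theorem. This proves the claim.

  Triangulate $F\times[0,1]^8$ by taking the cylinder of an isomorphism
  eight times. Call the result $\widehat F$, so that
  $\widehat F\searrow F$. Let $T_2=T_1\cup\widehat F$, glued along $F$.
  It has dimension $12$.

  \medskip
  \emph{Step 3: two schedules.} The first schedule builds $T_2$ from
  $K$. Add $X$ as in Step 1, and then add $M$ by pairs. The complex
  $X\cup D^+$ has a schedule from a vertex: build $D^+$ by pairs, and
  then build $X$ from $K$. Coning this schedule completes $T_1$. Finally
  add $\widehat F$ by pairs. Every single has the form $\sigma$ or
  $v*\sigma$, where $\sigma$ is a single of Step 1.

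  The second schedule builds $T_2$ from $\widehat F$. The missing
  simplices are exactly $\sigma$ and $v*\sigma$ for
  $\sigma\in X\setminus K'$. Take these as pairs, in order of dimension.
  This schedule has no singles.

  Let $r$ be the constant in (F3), and put $L=\sd^rT_2$ and
  $K_0=\sd^rK$. Subdividing the first schedule builds $L$ from $K_0$,
  and each single still identifies an unsound line. The fixed collapse
  of $\sd^r\widehat F$ and the subdivided second schedule build $L$ from
  a vertex without singles. Coning the latter schedule builds $T=v'*L$
  from $L$ without singles. This gives the required schedule of $T$ from
  $K_0$.

  It remains to schedule $K_0$. Remove one open triangle from the
  subdivided disc of each of its two cells. What is left of each disc
  collapses to its boundary, and the cylinders collapse to the cycles
  $a$ and $b$. Removing one edge from each cycle leaves a tree.
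  Reversing these moves gives the five stated singles.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
  A direction $\delta$ is a cone point of $\Lambda(u)$ under the
  following two conditions. First, $-\delta\notin\Lambda(u)$. Second,
  $w+\delta$ is lower than $u$ for every corner $w$, including $u$
  itself, of every lower cube at $u$ orthogonal to $\delta$. Below, $w$
  always denotes such a corner, and $u=(J,z)$.

  \emph{Phases 1 and 3, other than base nodes.} Let $u$ represent
  $\sigma$. Choose a free coordinate $z_l$ that differs from its base
  value, and let $\delta$ move it toward that value. The opposite move
  does not descend. Adding the color $l$ does not descend either. For
  that, the new node would have to represent the partner of $\sigma$,
  and $z_l$ would have its base value. Hence $z_l$ is free at $w$, and
  $w+\delta$ represents the same simplex as $w$. If $u\in Z_*$, both
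  nodes lie in $Z_*$. If their simplex is $\sigma$, then $w+\delta$ is
  closer to the base node than $w$ is. Otherwise their simplex precedes
  $\sigma$. In both cases $w+\delta$ is lower than $u$.

  \emph{Base nodes.} No change of $z$ descends. Changing a free
  coordinate moves away from the base node, and changing any other
  coordinate produces an odd name. Only changes of colors remain. Recall
  that the nodes with no colors are higher than $u$.
  \begin{itemize}
  \item For a single, no color can be added, and any proper subset of
    $J$ can be removed. The lower link is the boundary of the simplex on
    $J$.
  \item Let $\sigma\subset\tau$ be a pair with extra color $j$. At the
    base node of $\tau$, no color can be added, and exactly the subsets
    of $J\setminus\{j\}$ can be removed. The lower link is a nonempty
    full simplex.
  \item At the base node of $\sigma$, any proper subset of $J$ can be
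    removed, and independently $j$ can be added. Indeed, all nodes so
    reached represent $\tau$ or faces of $\tau$ from earlier steps. No
    other color can be added. The lower link is a cone.
  \end{itemize}

  \emph{Phase 2.} Some coordinate satisfies $z_l>c$. Let $\delta$
  decrease it; the opposite move does not descend. The corner $w$ has
  the same $z_l$, so it lies in phase 2 and this coordinate is free.
  Then $w+\delta$ represents the same simplex and is lower than $w$.

  \emph{Phase 4.} Let $\delta$ add the color $0$. The corner $w$ either
  has no colors or represents a simplex of $L$. Since $T=v'*L$, the node
  $w+\delta$ represents a simplex of $T$ and is lower than $u$.

  \emph{Phase 5.} Adding a color gives a higher node of phase 5. Hence
  the colors of $w$ form a subset of $J$. Let $\delta$ remove any color
  of $J$. Then $w+\delta$ has fewer colors than $u$ and is lower than
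  $u$.

  \emph{The well.} For a vertex $q$ of $K_0$, let $U_q$ be the set of
  nodes of $Z_*$ that represent simplices containing $q$. Consider a
  cube of $[Z_*]$. Its smallest color set is nonempty. The corresponding
  coordinates of $z$ are constant on the cube, because names are even.
  So the complexes $[U_q]$ cover $[Z_*]$. The intersection of the
  $[U_q]$ over $q\in\sigma$ is empty unless $\sigma\in K_0$. In that
  case, shrinking the other color coordinates to zero retracts it onto
  the box of nodes of $Z_*$ that represent $\sigma$, so it is
  contractible. The nerve theorem gives $[Z_*]\simeq K_0$.
\end{proof}

\section{Smoothing the landscape}

Consider the map that, in each coordinate, sends every interval
$[2k-\frac34,2k+\frac34]$, $k\in\ZZ$, to $2k$ and is affine in between.
It takes $P'$ into $P$, and on $P$ it is homotopic to the identity. Thus
$P\subset P'$ is injective on $\pi_1$ and is not null-homotopic.

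\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
  Let $d=27$ and take the injective integer energy of
  Section~\ref{sec:lattice}. Extend it to $\ZZ^d$ by listing the new
  nodes last, in order of $\ell^1$ distance from $V$. At a new node, any
  direction toward $V$ is a cone point of the lower link.

  \emph{A function on cubes.} At a regular node $u$, choose a cone point
  $\delta(u)$ of $\Lambda(u)$. At a critical node, choose any vertex
  $\delta(u)$ of $\Lambda(u)$, if there is one. For the lower cube $Q$
  at $u$ spanned by the set of directions $I$, put
  \[
    \Phi(Q)=(d+2)\,h(u)+|I\setminus\{\delta(u)\}| .
  \]
  If $Q'$ is a facet of $Q$, then $\Phi(Q)\ge\Phi(Q')+1$, unless both
  are lower cubes at $u$ and differ by $\delta(u)$. In that case the
  values are equal, and we call the cubes \emph{matched}. Each cube has
  at most one partner. By Proposition~\ref{prop:lattice}, the unmatched
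  cubes correspond bijectively to the critical nodes.

  Identify each cube with twice its center, a point $p\in\ZZ^d$. Of two
  adjacent integer points, the one with the even coordinate is a facet
  of the other.

  \emph{Interpolation.} Fix $C^2$ piecewise polynomial functions with
  rational data as follows.
  \begin{itemize}
  \item $\psi$ is even, equals $1$ on $[0,\frac14]$ and $0$ on
    $[\frac34,\infty)$, has $\psi'<0$ in between, and satisfies
    $\psi(s)+\psi(1-s)=1$ on $[0,1]$.
  \item $\omega$ has period $2$ and equals $3s^2-2|s|^3$ on $[-1,1]$.
  \item $\chi$ equals $1$ on $[-0.4,0.4]$ and vanishes outside
    $[-0.45,0.45]$.
  \item $\beta$ has derivative $-1$ on $[-0.4,1.4]$ and vanishes outside
    $[-0.45,1.45]$.
  \end{itemize}
  Put $f_0(x)=\sum_p\Phi(p)\prod_i\psi(x_i-p_i)$. For a matched pair
  $p$ and $q=p\pm e_j$ with $p_j$ even, write $s=\pm(x_j-p_j)$ and
  \[
    g_{pq}(x)=\beta(s)\prod_{l\ne j}\chi(x_l-p_l).
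  \]
  The function $g_{pq}$ vanishes outside the box given by
  $-0.45\le s\le1.45$ and $|x_l-p_l|\le0.45$ for $l\ne j$. The boxes of
  different pairs are disjoint. For rational constants
  $0<\varepsilon\ll\eta\ll1$ depending only on $d$, define
  \[
    f=f_0+\varepsilon\sum_i\omega(x_i)+\eta\sum_{\{p,q\}}g_{pq}.
  \]
  Only boundedly many terms are nonzero near any point, which gives (1).

  \emph{The gradient.} The derivative $\partial_lf_0$ is a weighted sum
  of differences of $\Phi$ in direction $l$. Each term is zero or has
  the sign of $\omega'(x_l)$. So, outside the boxes,
  $|\partial_lf|\ge\varepsilon|\omega'(x_l)|$ for every $l$. Inside the
  box of a pair there are three cases.
  \begin{enumerate}
  \item[(a)] Suppose that $|x_l-p_l|\ge0.4$ for some $l\ne j$, or that
    $s\notin(-0.4,1.4)$, in which case take $l=j$. Consider whichever of
    $p,q$ is nearer to $x$, and its neighbor toward $x$ in direction
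    $l$. These two are not matched. Their difference contributes at
    least $2^{1-d}\min_{[0.4,0.45]}|\psi'|$ to $|\partial_lf_0|$. For
    small $\eta$, this is more than twice $\eta|\nabla g_{pq}|$.
  \item[(b)] Otherwise, suppose that $|x_l-p_l|\ge\frac14$ for some
    $l\ne j$. Then $\partial_lg_{pq}=0$, and
    $|\partial_lf|\ge\varepsilon|\omega'(x_l)|\ge\varepsilon$.
  \item[(c)] In the remaining region, $f_0$ is a nonincreasing function
    of $s$ alone. Hence
    $\partial_sf\le-\eta+\varepsilon\max|\omega'|\le-\eta/2$.
  \end{enumerate}
  It follows that $|\nabla f|$ is at least a constant $\varepsilon_0>0$,
  except within distance $\frac14$, in the maximum norm, of an unmatched
  point $p$. There $f=\Phi(p)+\varepsilon\sum_i\omega(x_i)$, whose only
  critical point is the nondegenerate point $p$.

  \emph{The level.} Let $\lambda=(d+2)\max_{Z_*}h+d+1$. Then
  $\Phi(p)\le\lambda-1$ for $p\in P$, and $\Phi(p)\ge\lambda+1$
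  otherwise. On $P$, the function $f_0$ is an average of values of the
  first kind. Outside $P'$, it is an average of values of the second
  kind. Also $f_0\to+\infty$ at infinity, and $|f-f_0|<\frac12$ for
  small $\eta$ and $\varepsilon$. This gives (2).

  Finally, a point as in (3) rounds to an unmatched cube outside
  $[Z_*]$. Its highest corner is a critical node outside $Z_*$, which
  yields an unsound line and hence a solution.
\end{proof}

\end{document}
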